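# Shape and topology in the large deviations of the critical planar Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The probability distribution function (PDF) of a critical order parameter is expected to decay as a compressed exponential, with a power-law prefactor of exponent $\psi=(\delta-1)/2$ for a periodic one-component system. We determine this tail rigorously for the two-dimensional Ising model in any piecewise analytic domain without cusps, with free or plus boundary conditions. In the scaling limit it is $C\tilde s^{\psi}\exp(-a\tilde s^{16}+a'\tilde s^{8})$, where $\psi$ differs from $7$ by an explicit function of the Euler characteristic and the corner angles. For a square, $\psi=6$. We also show that this exponent governs the finite square lattice, uniformly across the universal and non-universal large deviations.

## I. Introduction

Rare fluctuations of a critical system can be universal, although those of weakly correlated variables are not. For the magnetization per spin $s$ of a system of size $L$, the standard prediction is

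$$P_L(s)\propto s^{\psi}e^{-aL^ds^{\delta+1}},\qquad \psi=\frac{\delta-1}{2},\tag{1}$$

where $\delta$ is the critical isotherm exponent [1–3]. Balog, Delamotte and Rançon [1] supported Eq. (1), and its $O(n)$ version, for periodic boundary conditions. They argued that a free boundary adds a surface term that hides the prefactor, and they left open whether a prefactor survives.

In two dimensions, $\delta=15$ and the predicted exponent is $7$. It has been tested numerically on the torus [4], and Ref. [3] notes that corners would add logarithms to the free energy. For systems with a boundary, the rigorous asymptotics known to us stop at the leading exponential [5]. Camia, El Dakkak and Peccati [6] related the prefactor to the influence of the boundary on the mean magnetization.

The closest result is that of Liu, Shao, Shi *et al.* [7], who consider an observation window inside the *infinite* system. For convex polygonal windows and smooth simply connected ones, they obtain the scaling-limit tail, with $\psi=58/9$ for a square and $19/3$ for a smooth window. As in [6,7], we approach the free energy through the magnetization near the boundary, and as in [7] we conclude by Fourier inversion. We treat finite systems, allow holes and reentrant or curved corners, and go beyond the scaling limit.

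We have two objectives. The first is the universal tail. Let $\Omega$ have Euler characteristic $\chi$ (one minus the number of holes), boundary curvature $k$ and interior corner angles $\theta_j$. Set

$$\mathcal K=\frac1{12\pi}\int_{\partial\Omega}k+\frac1{24}\sum_j\Big(\frac\pi{\theta_j}-\frac{\theta_j}\pi\Big)=\frac\chi6+\sum_j\frac{(\pi-\theta_j)^2}{24\pi\theta_j}.\tag{2}$$

The two forms agree by the Gauss–Bonnet theorem. This is the constant term of the heat trace [8]. Cardy and Peschel [9] predicted that the central charge times $\mathcal K\ln L$ appears in the critical free energy.

**Theorem 1.** *Let $\Omega$ be admissible (Sec. II A), with free or plus boundary conditions and mesh $1/L$. The limit law of $L^{-15/8}\sum_z\sigma_z$ has a density $p$, and as $\tilde s\to+\infty$,*

$$p(\tilde s)\sim C_\Omega\,\tilde s^{\psi}\exp\big(-a\tilde s^{16}+a'\tilde s^{8}\big),\qquad \psi=7-4\mathcal K,\tag{3}$$

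*with $C_\Omega>0$ and*

$$a=\frac A{15}\Big(\frac{15}{16A}\Big)^{16},\quad a'=B\Big(\frac{15}{16A}\Big)^{8},\quad A=f|\Omega|,\quad B=b|\partial\Omega|.$$

*The constant $f>0$ is the same for all domains and both boundary conditions. The constant $b$ depends only on the boundary condition. It is negative for free and positive for plus.*

| Domain | Equilateral triangle | Rectangle | L-shape | Disk | Smooth, $g$ holes |
|---|---|---|---|---|---|
| $\psi$ | $17/3$ | $6$ | $53/9$ | $19/3$ | $(19+2g)/3$ |

Corners lower $\psi$, whereas those of an observation window raise it [7].

The second objective is to remove the limit $L\to\infty$ at fixed $\tilde s$.

**Theorem 2.** *Let $M$ be the total spin of the critical $L\times L$ square, with free or plus boundary conditions, and fix $s_0<1$. As $\tilde s=sL^{1/8}\to\infty$, uniformly over the allowed values $s\le s_0$,*

$$\mathbb P(M=sL^2)=L^{-15/8}\,\tilde s^{\,6+o(1)}\exp\big(-L^2U(s)+L\Sigma(s)\big).\tag{4}$$

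*Here $U$ and $\Sigma$ are the bulk and surface free energies of Eq. (25). They satisfy $U\sim as^{16}$ and $\Sigma\sim a's^8$ as $s\to0$, with the constants of the unit square.*

Section II collects the tools. Theorems 1 and 2 are proved in Secs. III and IV and discussed in Sec. V. Three technical steps are in the appendices.

## II. A short reminder on the Ising model in a domain

### A. Model and domains

The spins $\sigma_z=\pm1$ live on subgraphs of $\Omega\cap L^{-1}\mathbb Z^2$ that approximate $\Omega$ in the Carathéodory sense of [11]. Their weight is $\exp(\beta_c\sum_{z\sim z'}\sigma_z\sigma_{z'}+\sum_zH_z\sigma_z)$ with $H_z\ge0$, and the theorems concern $H_z=0$. The plus boundary condition acts as an extra positive field on the boundary sites.

We write $\mathbb H$ for the upper half-plane, $\mathbb B$ for the unit disk and $\mathbb B^+=\mathbb B\cap\mathbb H$. The distance to the boundary is $d(z)$. Positive constants $c,C$ may change from line to line.

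A function $u$ on $\overline{\mathbb B^+}$ is *regular* if it is continuous, is $C^2$ away from $0$, and satisfies $|\nabla^ju(w)|\le C|w|^{\gamma-j}$ for $j=1,2$ and some $\gamma\in(0,1)$.

Let $\Omega$ be a bounded domain whose boundary consists of finitely many disjoint Jordan curves. For $z_0\in\partial\Omega$, map $\mathbb H$ conformally onto the side of the curve through $z_0$ that contains $\Omega$, sending $0$ to $z_0$. The restriction $\Phi:D\to\Omega$ is a *chart*, scaled so that $D\cap\mathbb B=\mathbb B^+$. We call $\Omega$ *admissible* if every boundary point has a chart with

$$|\Phi'(w)|=\alpha|w|^{\alpha-1}e^{u(w)},\qquad u\text{ regular},\quad 0<\alpha<2.\tag{5}$$

The interior angle at $z_0$ is $\theta=\alpha\pi$. Piecewise analytic domains with angles in $(0,2\pi)$ are admissible. This follows from Schwarz reflection and from Lehman's expansion of $\Phi$ at a corner, which can be differentiated termwise [10].

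### B. Known results

We use the Griffiths, FKG and GHS inequalities, the Lee–Yang theorem, and the Fortuin–Kasteleyn (FK) representation with a ghost vertex [16]. For a uniform lattice field $H>0$, put $\xi=\min(H,1)^{-8/15}$. We also need five results on the critical model. The last four are stated in lattice units.

**(K1)** In a finitely connected domain $D$ at zero field, $L^{n/8}\langle\sigma_{z_1}\cdots\sigma_{z_n}\rangle$ converges to a function $G_D$, conformally covariant with weight $1/8$ at each point [11]. The explicit free two-point function satisfies $G_{\mathbb H}(i\tau,\zeta)\le C\tau^{3/8}|i\tau-\zeta|^{-5/8}$.

**(K2)** At zero field, $\langle\sigma_0\sigma_z\rangle_{\mathbb Z^2}\le C|z|^{-1/4}$. The magnetization at the center of a plus box of radius $r$ is at most $Cr^{-1/8}$ [12,15].

**(K3)** In the zero-field FK model, a rectangle of fixed aspect ratio has an open crossing with probability bounded below, uniformly in its size and boundary condition. The same holds for dual crossings [12].

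**(K4)** Given $\epsilon>0$, there is a $J$ such that the following holds for all small $H$. In the free FK model with ghost on a square of side $3J\xi$, with probability at least $1-\epsilon$, the central square of side $J\xi$ is surrounded by a circuit of vertices that are all connected to the ghost. This is the necklace estimate of Camia, Jiang and Newman [13, Sec. 3].

**(K5)** Let $w^{(N)}(H)$ be the logarithm of the partition function, per unit length, of a strip with $N$ rows. Then

$$w^{(N)}(0)=Nw_b^0+2w_s^0+\frac{\pi}{48N}+o(1/N).\tag{6}$$

This is the exact result for free boundaries [14]. The plus strip is Kramers–Wannier dual to the free strip with $N+1$ rows, so it obeys Eq. (6) with another value of $w_s^0$.

### C. Inhomogeneous fields

Take first $h\ge0$ bounded and of bounded support, and let $H_z$ be $L^{-15/8}$ times its cell average. The Griffiths inequalities and (K2) bound the $n$-point function by $\prod_iC(Ld_i)^{-1/8}$, where $d_i$ is the distance from $z_i$ to the boundary and the other points. This bound is integrable, so all moments of $\sum H_z\sigma_z$ converge, as in [5]. By GHS, the generating function at $th$ is at most $e^{C(t+t^2)}$. It therefore converges to

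$$Z_D[h]=\sum_{n\ge0}\frac1{n!}\int G_D(z_1,\dots,z_n)\prod_ih(z_i)\,d^2z_i .$$

In the same way, $L^{1/8}\langle\sigma_z\rangle$ and $L^{1/4}\langle\sigma_z;\sigma_\zeta\rangle$ converge to functions $m_h(z)$ and $\Gamma_h(z,\zeta)$.

Unbounded domains are reached by exhaustion, since (K1) makes $G_D$ continuous in $D$. General fields $h\ge0$ are reached by increasing truncations, along which $m_h$ increases and $\Gamma_h$ decreases.

For $h\ge0$ and $h+\phi\ge0$, put $I(z)=\int|z-\zeta|^{-1/4}|\phi(\zeta)|\,d^2\zeta$. Then, for any Borel set $E$,

$$|m_{h+\phi}(z)-m_h(z)|\le CI(z),\tag{7}$$

$$\Big|m_{h+\phi}(z)-m_h(z)-\int\Gamma_h(z,\cdot)\phi\Big|\le CI(z)\int m_{h+|\phi|}|\phi|,\tag{8}$$

$$\int_E\Gamma_h(z,\cdot)h\le m_h(z)-m_{h1_{E^c}}(z).\tag{9}$$

All three are inherited from the lattice. GHS and (K2) give $0\le\Gamma_h\le C|z-\zeta|^{-1/4}$, hence Eq. (7). Equation (9) is the GHS concavity of $m$. Equation (8) follows from Taylor's formula and from

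$$0\le-\langle\sigma_1;\sigma_2;\sigma_3\rangle\le\langle\sigma_2\rangle\langle\sigma_1;\sigma_3\rangle+\langle\sigma_3\rangle\langle\sigma_1;\sigma_2\rangle ,$$

which combines GHS with $\langle\sigma_1;\sigma_2\sigma_3\rangle\ge0$.

We parametrize the field by the local mass $\mu=h^{8/15}$ and define

$$\rho_{D,\mu}=\tfrac{15}8\,h\,m_h=\frac{\delta\ln Z_D}{\delta\ln\mu}.$$

By (K1), $Z_D$ and $\rho\,d^2z$ are conformally invariant when $\mu|dz|$ is transported as a metric.

### D. Locality

The field screens the system beyond the distance $1/\mu$, including along a free boundary. Let

$$\Lambda(z)=\Big(r^{-1}+\sup_{|\zeta-z|<r}\mu(\zeta)\Big)^{1/8},\qquad r=\tfrac12\min\big(d(z),\tfrac18\big).$$

The following lemma is proved in Appendix A.

**Lemma 1.** *One always has $m(z)\le C\Lambda(z)$. In the comparisons below, shared boundaries carry the same boundary condition.*

*(a) Suppose that $(D,\mu)$ and $(D',\mu')$ coincide in $\mathbb B$, that $D\cap\mathbb B$ is $\mathbb B$ or $\mathbb B^+$, and that $\mu\ge R$ for $1/2<|z|<1$. Then $|m(z)-m'(z)|\le C\Lambda(z)e^{-cR}$ for $|z|\le1/4$.*

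*(b) Consider two rectangles of $\mathbb Z^2$, possibly unbounded, with sides at least $n$ and uniform field $H$. If they coincide within distance $n$ of a site $z$, their magnetizations at $z$ differ by at most $C\min(d(z)+1,\xi,n)^{-1/8}e^{-cn/\xi}$.*

*(c) In the strip $\mathbb S=\{0<\operatorname{Im}z<1\}$, with any nonnegative field, changing the field or the domain beyond distance $T\ge2$ from $z$ changes $m(z)$ by at most $C\Lambda(z)e^{-cT}$. This also holds for $L^{1/8}\langle\sigma_z\rangle$, uniformly in $L$.*

By (a), the value of $\rho$ at the center of a large disk with $\mu=1$ has a limit $2f$, independent of the boundary condition. It is positive, because it increases with the radius in the free case.

Define the excess density $\bar\rho=\rho-2f\mu^2$. Applying (a) to the disk of radius $d=d(z)$ gives, for any planar domain with constant mass $\ell$,

$$|\bar\rho(z)|\le C\ell^2(\ell d)^{-1/8}e^{-c\ell d}.\tag{10}$$

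The half-plane profile $g_0(\tau)=\bar\rho_{\mathbb H,1}(i\tau)$ is thus integrable, and we set $b=\int_0^\infty g_0$.

By the Griffiths inequalities, $g_0\ge0$ for plus and $g_0\le0$ for free boundary conditions. For plus, $m(i\tau)\ge c\tau^{-1/8}$, so $b>0$. For free, truncate the field at radius $r=\ln^2\tau$. Lemma 1(a), concavity and (K1) give

$$m(i\tau)\le C\tau^{3/8}r^{11/8}+C\tau^{-1/8}e^{-cr}\to0\qquad(\tau\to0),$$

so $b<0$.

## III. Universal large deviations

Let $W(h)=\ln Z_\Omega[h]$ for the constant field $h=\ell^{15/8}$, so that $\ell\,\partial_\ell W=\int_\Omega\rho$. We expand this integral in local geometric terms and then compute their coefficients.

### A. Smooth boundaries

For constants $\kappa_0,\kappa_1$ and the inward normal derivative $\partial_n$, define

$$\mathcal E_{D,\mu}[v]=\int_D\bar\rho\,v-\int_{\partial D}\Big(b\mu v+\kappa_0(k-\partial_n\ln\mu)v+\kappa_1\partial_nv\Big)|dz| .\tag{11}$$

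This functional is conformally invariant, since $(k-\partial_n\ln\mu)|dz|$ is the geodesic curvature element of $\mu|dz|$.

**Lemma 2.** *There are $\kappa_0,\kappa_1$, depending only on the boundary condition, with the following property. Let $D\cap\mathbb B=\mathbb B^+$ and $\mu=|\Phi'|=\lambda e^u$, where $\Phi$ is an injective conformal map of $D$ and $\lambda\ge1$. Let $v$ be supported in $|z|\le1/2$. Then $|\mathcal E_{D,\mu}[v]|\le C\lambda^{-1/2}$, where $C$ depends only on the $C^2(\mathbb B^+)$ norms of $u$ and $v$.*

*Proof.* Koebe's quarter theorem and Eq. (10) give

$$|\bar\rho(x+iy)|\le C\lambda^2(\lambda y)^{-1/8}e^{-c\lambda y}.\tag{12}$$

We may therefore assume that $\lambda$ is large. Put $R=\ln^2\lambda$. Fix $x$, write $\mu_0=\mu(x)$, and use the coordinates $\zeta=\mu_0(z-x)$ and $\tau=\mu_0y$. By Eq. (12), the region $\tau>R$ is negligible.

For $|\zeta|<4R$, the field in the new coordinate is $1+\phi$, with

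$$\phi(\zeta)=\tfrac{15}8\mu_0^{-1}\nabla u(x)\cdot\zeta+O(R^2\lambda^{-2}).$$

Lemma 1(a) lets us replace the domain by $\mathbb H$ and set $\phi=0$ for $|\zeta|\ge4R$. The error in $m(i\tau)$ is $O((1+\tau^{-1/8})e^{-cR})$.

Now apply Eq. (8) around the unit field. By Eq. (9) and Lemma 1(a),

$$\int_{|\zeta|>r}\Gamma_1(i\tau,\zeta)\,d^2\zeta\le C(1+\tau^{-1/8})e^{-cr}\qquad(r\ge4\tau),$$

so the linear term can be extended to all of $\mathbb H$. Its part proportional to $\partial_xu$ vanishes by reflection symmetry. Hence, for $\tau\le R$,

$$\bar\rho(x+iy)=\mu_0^2g_0(\tau)+\mu_0\,\partial_yu(x)\,g_1(\tau)+O\big((1+\tau^{-1/8})R^C\big),\tag{13}$$

where

$$g_1(\tau)=\tfrac{15}8\tau\rho_{\mathbb H,1}(i\tau)-4f\tau+\big(\tfrac{15}8\big)^2\int_{\mathbb H}\Gamma_1(i\tau,\zeta)\operatorname{Im}\zeta\,d^2\zeta .$$

For small $\tau$, $g_1=O(\tau^{-1/8})$. For large $\tau$, compare Eqs. (12) and (13) in the example $\mu=\lambda|z+i|^{-2}$ on $\mathbb H$, at $x=0$. This gives

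$$|g_1(\tau)|\le C\lambda e^{-c\tau}+C\lambda^{-1}R^C.$$

The choice $\lambda=e^{c\tau/2}$ satisfies $\tau\le R$ and shows that $g_1$ decays exponentially.

Finally, integrate Eq. (13) against $v(x)+y\,\partial_yv(x)+O(y^2)$. We obtain the boundary terms of Eq. (11), with $\kappa_0=-\int g_1$ and $\kappa_1=\int\tau g_0$, and an error $O(R^C/\lambda)$. ∎

### B. Corners

The wedge of angle $\theta=\alpha\pi$ with unit mass is equivalent to $(\mathbb H,\mu_\alpha)$, where $\mu_\alpha=\alpha|w|^{\alpha-1}$. Let $\Theta$ be a smooth radial cutoff, equal to $1$ for $|w|\le1/8$ and to $0$ for $|w|\ge1/4$. Put $\Theta_r(w)=\Theta(w/r)$.

Each dyadic half-annulus is covered by a bounded number of half-disks and interior disks. After rescaling, Lemma 2 applies to the former and Eq. (10) to the latter. The contribution to $\mathcal E$ from the scale $|w|\approx r\ge1$ is thus $O(r^{-\alpha/2})$, which is summable over dyadic $r$. By scaling, there is a number $\kappa(\theta)$ such that

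$$\mathcal E_{\mathbb H,\lambda\mu_\alpha}[\Theta]=\kappa(\theta)+O(\lambda^{-1/2}).\tag{14}$$

Lemma 2 also gives $\kappa(\pi)=0$.

**Lemma 3.** *Let $\Omega$ be admissible, with corners $z_j$, and let $v$ be bounded and regular in each chart. For some $\omega>0$,*

$$\mathcal E_{\Omega,\ell}[v]=\sum_j\kappa(\theta_j)v(z_j)+O(\ell^{-\omega}).\tag{15}$$

*Proof.* By a partition of unity and Eq. (10), we may assume that $v$ is supported in $|w|<1/2$ in one chart. There $\mu=\ell\mu_\alpha e^u$, and we absorb $e^{u(0)}$ into $\ell$.

Take a small $r$ with $\lambda=\ell r^\alpha\ge1$. Since $u$ and $v$ are regular, their rescaled $C^2$ norms are uniformly bounded on dyadic half-annuli. The dyadic argument above gives $\mathcal E[v(1-\Theta_r)]=O(\lambda^{-1/2})$.

For the remaining part $v\Theta_r$, rescale by $r$. On $\mathbb B^+$ the mass becomes $\lambda\mu_\alpha(1+O(r^\gamma))$ and the test function becomes $(v(0)+O(r^\gamma))\Theta$. We compare this system with the exact wedge in three steps.

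1. In both systems, replace the domain by $\mathbb H$ and remove the field outside $\mathbb B^+$. Since $\int_{|w|<1/4}h\Lambda\le C\lambda^2$, Lemma 1(a) bounds the error by $C\lambda^2e^{-c\lambda}$.
2. In the coordinate $w^\alpha$, both fields are now $\lambda^{15/8}(1+O(r^\gamma))$ on a unit sector. By Eq. (7), the area terms of Eq. (11) differ by $O(\lambda^{15/4}r^\gamma)$.
3. The normal derivatives of $\mu_\alpha$ and $\Theta$ vanish. Those of the rescaled $u$ and $v$ are $O(r^\gamma|w|^{\gamma-1})$. The boundary terms therefore differ by $O(\lambda r^\gamma)$.

With Eq. (14), we get

$$\mathcal E[v]=\kappa(\theta)v(0)+O(\lambda^{-1/2}+\lambda^{15/4}r^\gamma).$$

Choosing $\lambda$ to be a small positive power of $\ell$ proves the lemma. ∎

### C. Dependence on the angle

A conformal Ward identity expresses $\kappa(\theta)$ in terms of $\kappa_0$. The map $q=w/(w+i)$ sends $\mathbb H$ onto the disk $|q-\frac12|<\frac12$. Hence $\Phi=q^\alpha$ sends $\mathbb H$ onto an admissible domain with a single corner, of angle $\theta=\alpha\pi$.

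Dilations preserve $\mathbb H$, so the partition function with mass $\mu_t(w)=\ell e^t|\Phi'(e^tw)|$ does not depend on $t$. Its derivative at $t=0$ gives, for every $\ell$,

$$\int\rho\,v=0,\qquad v=1+\operatorname{Re}\frac{w\Phi''}{\Phi'}=\alpha-(\alpha+1)\operatorname{Re}q .\tag{16}$$

The differentiation is legitimate because $v$ is bounded.

Expand Eq. (16) by Lemma 3. The term of order $\ell^0$ must vanish. Since $v$ is harmonic and smooth on the closed $q$-disk, $\int\partial_nv=0$. At the corner, $v=\alpha$.

Parametrize the boundary by $q=e^{i\vartheta}\cos\vartheta$, with $|\vartheta|<\pi/2$. The tangent to its image has angle $(\alpha+1)\vartheta+\pi/2$, so

$$\int kv=(\alpha+1)\int_{-\pi/2}^{\pi/2}\big(\alpha-(\alpha+1)\cos^2\vartheta\big)\,d\vartheta=\frac\pi2(\alpha^2-1).$$

Thus $\alpha\kappa(\theta)+\frac\pi2\kappa_0(\alpha^2-1)=0$, that is,

$$\kappa(\theta)=\frac{\pi\kappa_0}2\Big(\frac\pi\theta-\frac\theta\pi\Big).\tag{17}$$

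### D. Thin wedges and the Casimir energy

We compute $\kappa_0$ from the limit $\theta\to0$. The map $e^{\theta z}/\theta$ identifies the wedge with the strip $\mathbb S$ carrying the mass $e^{\theta x}$. For $0\le\theta\le1$, put

$$Q_\theta(\lambda)=\int_0^1\bar\rho_{\mathbb S,\lambda e^{\theta x}}(iy)\,dy-2b\lambda .$$

We first show that $|Q_\theta(\lambda)|\le C\min(\lambda,1/\lambda)$, uniformly in $\theta$.

In the wedge, the point $iy$ with $y\le1/2$ lies at distance $\tau(y)=\lambda\sin(\theta y)/\theta$ from the nearest side. For $\theta=0$, read $\tau=\lambda y$ in a strip of width $\lambda$. The bound for $\lambda\le1$ follows from Eq. (10).

For $\lambda\ge1$, the other side is at distance at least $c\lambda$. Lemma 1(a) and Eq. (10) give

$$Q_\theta(\lambda)=2\lambda^2\int_0^{1/2}g_0(\tau(y))\,dy-2b\lambda+O(e^{-c\lambda}).$$

Since $\lambda\,dy=(1+O(\tau^2/\lambda^2))\,d\tau$, this is $O(1/\lambda)$.

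Next, $Q_\theta(\lambda)\to Q_0(\lambda)$ as $\theta\to0$. Indeed, Lemma 1(c) allows us to truncate the field at a large fixed distance, and Eq. (7) then applies.

In strip coordinates, the definition (14) reads $\theta\kappa(\theta)=\int_0^\infty Q_\theta\,d\lambda/\lambda$. Dominated convergence and Eq. (17) give

$$\frac{\pi^2\kappa_0}2=\int_0^\infty Q_0(\lambda)\frac{d\lambda}\lambda .$$

Equivalently, the free energy of the uniform strip satisfies, as $\lambda\to\infty$,

$$e(\lambda):=\int_0^\lambda\frac{d\lambda'}{\lambda'}\int_0^1\rho_{\mathbb S,\lambda'}(iy)\,dy=f\lambda^2+2b\lambda+\frac{\pi^2\kappa_0}2+o(1).\tag{18}$$

The same constant can be computed on the lattice. Fix $\lambda\ge1$ and let $H\to0$ with $N=\lceil\lambda\xi\rceil$. Write $w^{(N)}(H)-w^{(N)}(0)$ as the integral over the field of the magnetization of one column. Lemma 1(c) and dominated convergence give

$$N\big[w^{(N)}(H)-w^{(N)}(0)\big]\to e(\lambda).$$

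Appendix B shows that there are functions $w_b,w_s$ such that, for $N\ge\xi$,

$$w^{(N)}(H)=Nw_b(H)+2w_s(H)+O(N^{-1}e^{-cN/\xi}).\tag{19}$$

Put $f_H=\xi^2(w_b(H)-w_b^0)$ and $b_H=\xi(w_s(H)-w_s^0)$. Subtracting Eq. (6), we find

$$f_H(N/\xi)^2+2b_H(N/\xi)-\frac\pi{48}=e(\lambda)+O(e^{-c\lambda})+o(1).$$

Two values of $\lambda$ show that $(f_H,b_H)$ stays bounded. Any limit point $(f',b')$ then satisfies, for all $\lambda\ge1$,

$$e(\lambda)=f'\lambda^2+2b'\lambda-\frac{\pi}{48}+O(e^{-c\lambda}).$$

Comparison with Eq. (18) yields

$$f_H\to f,\qquad b_H\to b,\qquad\kappa_0=-\frac1{24\pi},\qquad\kappa(\theta)=-\frac1{48}\Big(\frac\pi\theta-\frac\theta\pi\Big).\tag{20}$$

### E. The tail of the PDF

Lemma 3 with $v=1$ now gives

$$\ell\,\partial_\ell W=2A\ell^2+B\ell-\tfrac12\mathcal K+O(\ell^{-\omega}).\tag{21}$$

The error is integrable against $d\ell/\ell$. Hence, for some constant $W_*$,

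$$W=A\ell^2+B\ell-\tfrac12\mathcal K\ln\ell+W_*+O(\ell^{-\omega}).\tag{22}$$

Appendix C shows that $p$ exists and justifies the saddle-point formula. As $h\to\infty$, uniformly in $\tilde s$,

$$p(\tilde s)=\frac{e^{W(h)-h\tilde s}}{\sqrt{2\pi W''(h)}}\Big[e^{-(\tilde s-W'(h))^2/2W''(h)}+o(1)\Big],\qquad h^2W''(h)\sim\frac{16}{225}A\ell^2.\tag{23}$$

Choose $\ell=(15\tilde s/16A)^8$, so that $h\tilde s=\frac{16}{15}A\ell^2$. By Eq. (21), $h(W'-\tilde s)=\frac8{15}B\ell+O(1)$, and the bracket in Eq. (23) tends to $e^{-2B^2/A}$. Therefore

$$p(\tilde s)\sim\frac{15\,e^{W_*-2B^2/A}}{4\sqrt{2\pi A}}\;\ell^{\,7/8-\mathcal K/2}\exp\Big(-\frac{A\ell^2}{15}+B\ell\Big).$$

Since $\ell\propto\tilde s^8$, this proves Theorem 1. ∎

## IV. Non-universal large deviations

We turn to the $L\times L$ square, for which $\mathcal K=1/4$. Put $\ell=L/\xi$, and let $Z_L(H)$ be the partition function. Appendix B gives, for $\ell\ge1$,

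$$\ln Z_L(H)=L^2w_b(H)+4Lw_s(H)+w_c(H)+O(e^{-c\ell}),\tag{24}$$

together with $\partial_H\ln Z_L=L^2w_b'(H)+O(\ell/H)$ for bounded $H$.

The bulk magnetization $w_b'$ increases continuously and strictly from $0$ to $1$ (Appendix C). For $0<s<1$, define $H$ by $w_b'(H)=s$, and set

$$U(s)=sH-w_b(H)+w_b^0,\qquad\Sigma(s)=4\big(w_s(H)-w_s^0\big).\tag{25}$$

Equation (20) and convexity give $s\sim\frac{16}{15}fH^{1/15}$ as $H\to0$. The stated asymptotics of $U$ and $\Sigma$ follow. For $s\le s_0$, the field $H$ is bounded and $\ell\asymp\tilde s^8$.

Write $\ln Z_L(0)=L^2w_b^0+4Lw_s^0+R_L$. We claim that, uniformly for bounded $H$,

$$w_c(H)-R_L=-\big(\tfrac18+o(1)\big)\ln\ell\qquad(\ell\to\infty).\tag{26}$$

To prove this, note that $W_L=\ln[Z_L(H)/Z_L(0)]$ converges to $W$, locally uniformly in $\ell$. Given $\epsilon>0$, Eqs. (20), (22) and (24) provide $\ell_0$ and $L_0>\ell_0$ such that

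$$\big|w_c(H)-R_L+\tfrac18\ln\ell-W_*\big|\le\epsilon\qquad(\ell_0\le\ell\le2\ell_0,\ L\ge L_0).\tag{27}$$

For $L_0\le L\le L'\le2L$, apply this to both sizes with $\xi=L/\ell_0$. We get

$$\big|R_{L'}-R_L-\tfrac18\ln(L'/L)\big|\le2\epsilon .$$

For general $(L,H)$ with $\ell$ large, iterate this inequality from $L$ down to $\max(\lceil\ell_0\xi\rceil,L_0)$. This takes $O(\ln\ell)$ steps. At the end, either Eq. (27) applies, or $H$ lies in a fixed compact subset of $(0,\infty)$, where $w_c$ is bounded. The total error is $O(\epsilon\ln\ell)+O_\epsilon(1)$, which proves Eq. (26).

By Appendix C, $H^2W_L''\asymp\ell^2$. The first formula of Eq. (23) also holds for $\frac12\mathbb P(M=sL^2)$, with $(W,h,\tilde s)$ replaced by $(W_L,H,sL^2)$. Since $W_L'-sL^2=O(\ell/H)$, the bracket is bounded above and below. Thus

$$\mathbb P(M=sL^2)\asymp\frac H\ell\;e^{w_c(H)-R_L}\exp\big(-L^2U(s)+L\Sigma(s)\big).$$

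Here $H/\ell\asymp L^{-15/8}\tilde s^7$, and Eq. (26) supplies a factor $\tilde s^{-1+o(1)}$. This proves Theorem 2. ∎

## V. Discussion and conclusion

In two dimensions, the surface term proposed in [1] is present with the predicted power $\tilde s^8$. A power-law prefactor survives behind it, but its exponent is in general not $(\delta-1)/2$.

The shift has a simple interpretation. The critical partition function contains the Cardy–Peschel factor $L^{\mathcal K/2}$. In a rare fluctuation the system is massive, and this factor is cut off at $\xi$. The ratio $(\xi/L)^{\mathcal K/2}\propto\tilde s^{-4\mathcal K}$ then multiplies the PDF. For a smooth domain, the tail determines the area, the perimeter and the number of holes.

The shift persists in the non-universal regime. At fixed $s\in(0,1)$, the prefactor in Eq. (4) is $L^{-9/8+o(1)}$, compared with $L^{-1}$ for $L^2$ independent spins.

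The same reasoning suggests a formula for a $d$-dimensional $O(n)$ system whose critical $\ln Z$ contains a term $\gamma_0\ln L$:

$$\psi=n\frac{\delta-1}2-\gamma_0\frac{\delta+1}d .$$

This extension is a conjecture, since our proofs are specific to the planar Ising model. We have also not treated the negative tail with plus boundary conditions, or removed the $o(1)$ in Eq. (4).

## Appendix A: Proof of Lemma 1

### 1. Long minus paths are unlikely

We work in lattice units, with the sup norm. Suppose that a graph with nonnegative fields contains a rectangle with sides between $n$ and $4n$, on which the field is at least $H$. The rectangle may touch the boundary. We show that

$$\mathbb P(\text{it contains a path of minus spins of diameter}\ge n/10)\le Ce^{-cn/\xi}.\tag{A1}$$

By monotonicity, it suffices to take $H$ small. Call a vertex *pinned* if it is FK-connected to the ghost. Pinned vertices have spin $+1$. Conditionally on the outside, the FK configuration in a subgraph dominates the free one with any smaller field.

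Fix a large integer $M_0$. Take $J$ from (K4) with $\epsilon=M_0^{-3}$, and use $J\xi$ as the unit of length. Consider a rectangular block with sides between $M_0$ and $4M_0$, and only connections inside it. Call the block *good* if the following two conditions hold.

1. Every unit grid square whose concentric triple lies in the block is surrounded, within that triple, by a pinned circuit.
2. Every boundary segment of length $M_0/100$ contains the base of a $1\times4$ rectangle, perpendicular to the side and at distance at least $4$ from the corners, that has an open lengthwise crossing.

Condition 1 fails with probability $O(1/M_0)$. By (K3), applied successively to disjoint rectangles, condition 2 fails with probability at most $CM_0e^{-cM_0}$.

In a good block, any path of diameter greater than $3$ that reaches distance $2$ from the boundary meets a pinned circuit. In particular, the open crossings of condition 2 are entirely pinned. An unpinned path of diameter greater than $3$ is therefore confined to the boundary layer, between two consecutive crossings. Its diameter is less than $M_0/4$.

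We may assume that $n/\xi$ is large. Tile the original rectangle by cells with sides between $M_0$ and $5M_0/4$, and associate to each cell the block formed with its neighbors. A long unpinned path yields a self-avoiding chain of $j\ge cn/\xi$ neighboring cells whose blocks are all bad. At least $j/16$ of these blocks are disjoint.

Let $\epsilon'$ bound the conditional probability that a block is bad. The probability of such a chain is at most $C(n/\xi)^2\,8^j\epsilon'^{\,j/16}$. For large $M_0$, this proves Eq. (A1).

In the strip with $N$ rows, a minus path covers the horizontal distance $TN$ from a given column with probability at most $Ce^{-cT}$. By FKG, it is enough to check this for zero field and free boundary conditions. By (K3), each $3N\times N$ block contains an open vertical crossing between two dual ones with conditional probability at least $c$. The corresponding clusters are distinct. Each is independently plus with probability $1/2$, and then blocks the path.

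### 2. From minus paths to magnetizations

Let $\mathcal B$ be a box of radius $r$ around $z$ inside the graph. Let $\mathfrak m$ be the magnetization at $z$ with plus spins on $\partial\mathcal B$. By GHS and (K2),

$$\mathfrak m\le C\big(r^{-1/8}+r^{7/4}\max_{\mathcal B}H\big).\tag{A2}$$

Taking $r$ no larger than the local value of $\xi$ gives $m\le C\Lambda$.

Suppose that two models coincide on a set $V\supset\mathcal B$. Let $\partial V$ consist of the vertices of $V$ that have a neighbor outside $V$ in either model. Let $\epsilon$ bound, in both models, the probability that a minus path joins $\partial V$ to a neighbor of $\mathcal B$.

The function $F=\mathfrak m+\langle\sigma_z\mid\sigma|_{\partial\mathcal B}\rangle$ is increasing, with values in $[0,2\mathfrak m]$. Let $\langle F\rangle^+$ be its mean with plus spins on $\partial V$.

Reveal the minus clusters that meet $\partial V$, together with their plus neighbors. With probability at least $1-\epsilon$, this exploration does not reach $\mathcal B$, and the unexplored region is bordered by plus spins. FKG then gives, in each model,

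$$(1-\epsilon)\langle F\rangle^+\le\langle F\rangle\le\langle F\rangle^+ .$$

The two magnetizations at $z$ thus differ by at most $2\epsilon\mathfrak m$.

Parts (b) and (c) follow from Eq. (A2) and the two path estimates. In part (a), the path must cross $1/2<|z|<1$. Cover the circle or semicircle $|z|=3/4$ by a bounded number of overlapping rectangles inside this region. Equation (A1), with $n\asymp L$ and $\xi\le L/R$, gives $\epsilon\le Ce^{-cR}$. ∎

## Appendix B: Bulk, surface and corner free energies

Let $m_{ij}$ be the magnetization of the lattice quarter-plane in column $i\ge1$ and row $j\ge1$. An index $\infty$ means that the corresponding side is removed. These limits exist by Lemma 1(b). Put

$$m_b=m_{\infty\infty},\qquad m_s=\sum_i(m_{i\infty}-m_b),\qquad m_c=\sum_{i,j}(m_{ij}-m_{i\infty}-m_{\infty j}+m_b).$$

By the same lemma, the two summands are bounded by

$$C\min(i,\xi)^{-1/8}e^{-ci/\xi}\quad\text{and}\quad C\min(i,j,\xi)^{-1/8}e^{-c\max(i,j)/\xi}.$$

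Hence $|m_s|\le C\xi^{7/8}$ and $|m_c|\le C\xi^{15/8}$.

Compare each site of the square with the quarter-plane at its nearest corner, and sum over sites. For $\ell=L/\xi\ge1$,

$$\partial_H\ln Z_L=L^2m_b+4Lm_s+4m_c+O(\xi^{15/8}e^{-c\ell}).$$

In the same way, for $N\ge\xi$,

$$\partial_Hw^{(N)}=Nm_b+2m_s+O(N^{-1}\xi^{15/8}e^{-cN/\xi}).$$

For $H\ge1$, every magnetization is $1-O(e^{-2H})$. Taking the geometric mean of this bound and Lemma 1(b) gives an extra factor $e^{-H}$ in both errors and in the bounds on $m_s$ and $m_c$.

We can therefore integrate from $H$ to $\infty$. At infinite field, $\ln Z_L-L^2H$ tends to a quadratic polynomial in $L$, and $w^{(N)}-NH$ tends to an affine function of $N$. Both limits are $\beta_c$ times a bond count, and they have the same bulk and surface coefficients. This yields Eqs. (19) and (24), with $w_b'=m_b$, $w_s'=m_s$ and $w_c'=4m_c$.

## Appendix C: Validity of the saddle-point formula

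On a graph with $n$ sites, the Lee–Yang theorem gives $Z(H)\propto e^{-nH}\prod_j(e^{2H}-\zeta_j)$ with $|\zeta_j|\le1$. Hence $\ln Z$ is holomorphic for $\operatorname{Re}H>0$, and there

$$\operatorname{Re}\partial_H\ln Z=\sum_j\operatorname{Re}\frac{e^{2H}+\zeta_j}{e^{2H}-\zeta_j}\ge0 .$$

These properties pass to the scaling limit and have two consequences.

- The real part of $W$ increases along horizontal lines.
- If rescaled functions $W(hz)/t$, with $h,t>0$, converge for $z>0$, then they converge locally uniformly for $\operatorname{Re}z>0$. Indeed, their derivatives have nonnegative real part and are bounded at $z=1$ by convexity, so they form a normal family.

### 1. Scaling limit

By Eq. (22), $W(hz)/\ell^2\to Az^{16/15}$, and so this holds locally uniformly in the right half-plane. Differentiating twice gives the asymptotics of $W''$ in Eq. (23).

The law tilted by $h$ has characteristic function $\varphi(t)=e^{W(h+it)-W(h)}$. By Taylor's formula, its centered and standardized version converges pointwise to the Gaussian one. It remains to dominate it.

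Fix $T$ so large that $\operatorname{Re}(T^{-1}+i)^{16/15}<0$. The function $\operatorname{Re}(1+i\tau)^{16/15}$ has a nondegenerate maximum at $0$ and decreases strictly for $\tau>0$. The convergence of $W(hz)/\ell^2$ and its derivatives therefore gives

$$|\varphi(t)|\le e^{-c\ell^2(t/h)^2}\qquad(|t|\le Th).\tag{C1}$$

For $|t|\ge Th$, use $W(h)\ge0$, horizontal monotonicity, and the same convergence at the scale $|t|$:

$$\ln|\varphi(t)|\le\operatorname{Re}W(|t|/T+it)\le-c\ell^2|t/h|^{16/15}.\tag{C2}$$

Thus $\varphi$ is integrable, so the tilted and untilted laws have densities. Fourier inversion and dominated convergence give Eq. (23).

### 2. Finite square

The total spin has spacing $2$, so the inversion integral runs over $|t|\le\pi/2$ with prefactor $1/\pi$. Conditionally on the even sublattice, the odd spins are independent and feel bounded fields. For bounded $H$, this gives

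$$|\varphi(t)|\le e^{-cL^2\sin^2t}.\tag{C3}$$

It is enough to consider sequences along which $\ell\to\infty$ and $H$ converges.

Suppose that $H\to H_*>0$. By Eqs. (24) and (26), $W_L(Hz)/L^2\to w_b(H_*z)-w_b^0$. Hence $w_b$ is analytic on $(0,\infty)$, and Eq. (C3) gives $w_b''>0$. Its derivative tends to $0$ as $H\to0$ by Eq. (A2), and to $1$ as $H\to\infty$. The Gaussian limit follows as above, with Eq. (C3) as the dominating bound.

Suppose that $H\to0$. Equations (20), (24) and (26) give $W_L(Hz)/\ell^2\to fz^{16/15}$, so Eq. (C1) holds. This convergence holds along every sequence with $H\to0$ and $\ell\to\infty$. Therefore Eq. (C2) holds for $TH\le|t|\le t_0$, with some fixed $t_0>0$.

By Eq. (C3), the range $t_0\le|t|\le\pi/2$ contributes $O(e^{-cL^2})$. This is negligible compared with $(W_L'')^{-1/2}\ge L^{-2}$. In both cases we obtain the lattice form of Eq. (23), with $H^2W_L''\asymp\ell^2$.
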